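\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{subsection}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
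\addtocounter{section}{-1}
\title{Global and vertical forms of Chow's moving lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Levine's moving lemma for the homotopy coniveau tower globally, on smooth quasi-projective schemes over a regular base, with no condition at finite residue fields. For Bloch's cycle complexes and for $K$-theory over a Dedekind scheme with perfect residue fields, we also move supports with respect to subschemes of the closed fibers. If such a base is semi-local, it follows that equi-dimensional and ordinary supports give the same theory, with integer coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the moving lemma behind the functoriality of the homotopy coniveau tower. Let $X$ be smooth over a base $B$, and let $E$ be a cohomology theory with supports. The spectrum $E^{(q)}(X,-)$ is built from the closed subsets of $X\times\Delta^n$ which meet all faces in codimension at least $q$. Asking also for good position with respect to a finite set $\sC$ of subschemes of $X$, up to an excess $e$, gives a map
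\begin{equation}\label{eq:main}
E^{(q)}(X,-)_{\sC,e}\to E^{(q)}(X,-).
\end{equation}
For $B$ regular of dimension at most one, Levine \cite[Theorem 2.6.2]{Le06} proves that \eqref{eq:main} is a weak equivalence Nisnevich locally on $X$, and for affine $X$ if $B$ is the spectrum of a field. He assumes that $E$ satisfies localization, Nisnevich excision and a Galois descent axiom for finite residue fields, and that every member of $\sC$ dominates a component of $B$.

Our first result, Theorem~\ref{thm:A}, shows that \eqref{eq:main} is a weak equivalence on all of $X$ whenever $X$ is quasi-projective. One does not have to localize on $X$ or on $B$, and the descent axiom is not needed. The base may be regular of any finite dimension. Dominance is then replaced by a condition on the fibers of the members of $\sC$, and this condition is necessary if the conclusion is to hold for all $E$ and $q$.

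In particular, for a general $E$ one cannot move supports with respect to a closed fiber. Our second result, Theorem~\ref{thm:B}, says that one can do so for algebraic cycles and for $K$-theory. For these two theories, over a Dedekind scheme with perfect residue fields such as $\Spec\Z$, the map \eqref{eq:main} is a weak equivalence for \emph{every} $\sC$ and $e$. Over a semi-local base of this kind, it follows that the equi-dimensional theory of \cite[\S8]{Le06} agrees with the ordinary one. That comparison is left open in \emph{loc.~cit.} in mixed characteristic. We do not settle it for imperfect residue fields or for bases of higher dimension.

For Bloch's complexes \cite{Bl86} on a smooth quasi-projective variety over a field, the moving lemma is due to Bloch and Levine (see \cite{Bl94, KL}). Kai \cite{Kai} proves a Nisnevich local version for cycles with modulus, and Schreieder \cite{Sch} moves the supports of individual cohomology classes over a field. Over a semi-local principal ideal domain, Xu \cite{Xu} moves cycles by translation with respect to flat subschemes. Gabber, Liu and Lorenzini \cite{GLL} move horizontal one-cycles on arithmetic schemes. D\'eglise, Feld and Jin \cite{DFJ} obtain functoriality over excellent bases by another method, after $\mathbb G_m$-stabilization. None of these results treats \eqref{eq:main} on a general smooth quasi-projective scheme in mixed characteristic.

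In outline, the proofs go as follows. When two support conditions differ by one unit of excess, the obstruction to moving a class lives on the germ of its support at a finite set of points. Homotopies of germs are easy to write down, but their closures need not be in good position. Proposition~\ref{prop:clean} corrects this by perturbing the germ on an \'etale neighborhood, one face at a time. The simplicial coordinates are perturbed too, and faces are preserved only near the finite set. This gives Theorem~\ref{thm:A}. For Theorem~\ref{thm:B}, a bisimplicial argument reduces us to a single point of a closed fiber. We contract the germ onto a horizontal lift of that point, and are left with a statement about divisors.

Several ingredients are borrowed. The induction on the excess and the use of Nisnevich excision follow \cite{Le06}, and our complete intersections play the role of Chow's projecting cone. The construction of a map by induction on faces is modeled on Suslin's \cite{Su00}. The bisimplicial argument adapts the iteration of the tower in \cite{Le08}, and semi-local simplices are used as in \cite{Su03, Le08}.

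\section{Preliminaries}
\subsection{Dimensions}
Throughout, $B$ is a regular noetherian separated scheme of finite Krull dimension, which we may take to be irreducible. Apart from semi-localizations, $B$-schemes are separated and of finite type. We call a $B$-scheme \emph{quasi-projective} if it has an ample invertible sheaf; for affine $B$ this is the usual notion.

For a point $y$ of a $B$-scheme, lying over $b\in B$, set
\[
\tr(y)=\operatorname{tr.deg}(k(y)/k(b)),\qquad \delta(y)=\tr(y)-\dim\sO_{B,b}.
\]
Since $B$ is universally catenary, $\delta$ is a dimension function: if $y'\in\bar y$, then $\delta(y)-\delta(y')$ is the codimension of $y'$ in $\bar y$. For a morphism $f$ we have $\delta(y)=\delta(f(y))+\operatorname{tr.deg}(k(y)/k(f(y)))$. We write $\delta(C)$ for the maximum of $\delta$ on a locally closed set $C$.

We fix a finite set $\Pi$ of closed points of $B$, possibly empty. Set $\epsilon(y)=1$ if $y$ lies over $\Pi$, and $\epsilon(y)=0$ otherwise.

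\subsection{Faces and triangulations}
Let $\Delta^n=\Spec\Z[t_0,\ldots,t_n]/(\sum t_i-1)$, and let $P$ be $\Delta^n$ or a product $\Delta^a\times\Delta^n$. The \emph{coordinates} of $P$ are the barycentric coordinates of its factors. A \emph{face} is a non-empty subscheme defined by the vanishing of some coordinates. We write $s$ for the coordinate on $\Delta^1$ which vanishes at the vertex $0$.

A \emph{simplex} of $P$ is a map $\gamma:\Delta^k\to P$ whose components are cosimplicial structure maps. Finitely many simplices are closed embeddings; we call them \emph{non-degenerate}. Every simplex is a codegeneracy followed by a non-degenerate simplex, and every face is the image of a non-degenerate simplex.

\subsection{Neighborhoods}
A finite subset $\Sigma$ of a quasi-projective scheme lies in an affine open subscheme, so it has a semi-local ring. If $\Sigma\subset D\subset N$ with $D$ a closed subscheme, an \emph{\'etale neighborhood of $D$} will mean an \'etale map $N'\to N$, with $N'$ affine, such that $N'\times_ND\to D$ is an open immersion whose image contains $\Sigma$. We regard $\Sigma$ as a subset of $N'$, and freely shrink $N'$ around $\Sigma$.

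\begin{lem}\label{lem:extend}
Let $N$ and $Y$ be quasi-projective, and let $\phi:D\to Y$ be a $B$-morphism which sends $\Sigma$ to points where $Y$ is smooth of relative dimension $d$. Then $\phi$ extends to an \'etale neighborhood of $D$ in $N$.
\end{lem}

\begin{proof}
The conormal sheaf of the graph of $\phi$ in $D\times_BY$ is free of rank $d$ near $\Sigma$, so the graph is defined there by $d$ equations. Lifts of these equations to $N\times_BY$ define the required neighborhood.
\end{proof}

\begin{lem}\label{lem:avoid}
Let $A$ be the semi-local ring of a finite subset $\Sigma$ of a quasi-projective scheme $Q$. Take $u\in A$ and an ideal $\fb\subset A$, and let $Q_0$ be the closure of $\Spec A/\fb$ in $Q$. For each finite set $\Xi\subset Q\setminus Q_0$, there is a section of an invertible sheaf on $Q$ which is non-zero at every point of $\Xi$, and which on $\Spec A$ has an equation in $u+\fb$.
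\end{lem}

\begin{proof}
Let $A'$ be the semi-local ring of $\Sigma\cup\Xi$ and $\fb'\subset A'$ the inverse image of $\fb$. Choose $u'\in A'$ mapping to a unit multiple of $u$. No prime in $\Xi$ contains $\fb'$, so some element of $u'+\fb'$ lies in none of them \cite[Theorem 124]{Kap}. Up to a unit of $A'$, this element extends to a section of a power of an ample sheaf.
\end{proof}

\section{The homotopy coniveau tower}
\subsection{Spectra with support}\label{sec:support}
Fix $q\ge0$. As in \cite[\S2.1]{Le06}, $E$ denotes an additive presheaf of spectra $(Y,W)\mapsto E^W(Y)$ on pairs with $Y$ smooth over $B$ and $W\subset Y$ closed of codimension at least $q$. A morphism $f:(Y',W')\to(Y,W)$ must satisfy $f^{-1}(W)\subset W'$. We write $E^W(Y')$ for $E^{f^{-1}(W)}(Y')$. For $W'\subset W\subset Y$, let $E^{W/W'}(Y)$ be the cofiber of $E^{W'}(Y)\to E^W(Y)$.

We always assume the first two of the three axioms of \cite[\S4]{Le06}.
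\begin{enumerate}
\item \emph{Localization.} $E^\emptyset(Y)$ is contractible, and restriction gives a weak equivalence $E^{W/W'}(Y)\simeq E^W(Y\setminus W')$.
\item \emph{Nisnevich excision.} If $f:Y'\to Y$ is \'etale and $f^{-1}(W)\to W$ is an isomorphism, then $E^W(Y)\to E^W(Y')$ is a weak equivalence.
\end{enumerate}

The main examples are $K$-theory with supports and the Eilenberg--Mac~Lane spectrum $z^q$ of codimension $q$ cycles with supports. These two also have push-forward maps. Let $N$ and $O$ be \'etale over $Y\times P$, and let $f:N\to O$ be a $B$-morphism which pulls each coordinate of $P$ back to a unit multiple of itself. Let $V\subset N$ be closed and proper over $O$, and of codimension at least $q$ over each face $G$. For $E=K$ or $z^q$ there are maps
\begin{equation}\label{eq:push}
f_*:E^V(N_G)\to E^{f(V)}(O_G),
\end{equation}
natural in $G$. For cycles, naturality is the projection formula for Cartier divisors \cite[\S2.3, \S20.1]{Ful}. For $K$-theory one applies $Rf_*$ to perfect complexes with support \cite{TT}; the result is perfect because $O_G$ is regular, and naturality is Tor-independent base change. If $f$ is an open immersion, $f_*$ is inverse to $f^*$.

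\subsection{Good position}
A \emph{support condition} $\sS$ on $Y$ consists of families $\sS(n)$ of closed subsets of $Y\times\Delta^n$, stable under finite unions, closed subsets, and inverse images by the cosimplicial structure maps. If its members have codimension at least $q$, it defines a simplicial spectrum
\[
E^\sS:\ n\mapsto\hocolim_{W\in\sS(n)}E^W(Y\times\Delta^n),
\]
which we identify with its total spectrum.

Let $\sC$ be a finite set of irreducible locally closed subsets of a smooth $B$-scheme $X$, and let $e:\sC\to\N$ be a function. The spectrum $E^{(q)}(X,-)$ is defined by the $W$ which meet $X\times F$ in codimension at least $q$ for all faces $F$. For $E^{(q)}(X,-)_{\sC,e}$ one requires in addition that
\[
\codim_{C\times F}\big(W\cap(C\times F)\big)\ge q-e(C)
\]
for all $F$ and all $C\in\sC$. Here are our main results.

\begin{thm}\label{thm:A}
Let $X$ be a smooth quasi-projective $B$-scheme. The following conditions on $(\sC,e)$ are equivalent.
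\begin{enumerate}
\item For all $q\ge0$ and all $E$ satisfying localization and Nisnevich excision, $E^{(q)}(X,-)_{\sC,e}\to E^{(q)}(X,-)$ is a weak equivalence.
\item For all $C\in\sC$ and $b\in B$, $\codim_{X_b}C_b\ge\codim_XC-e(C)$.
\end{enumerate}
\end{thm}

Condition (2) holds if each $C$ is flat over $B$, so it holds under the hypotheses of \cite[Theorem 2.6.2]{Le06}. For an arbitrary smooth $X$, the theorem applies to every affine open subscheme.

\begin{thm}\label{thm:B}
Suppose that $B$ has dimension one and that its closed points have perfect residue fields. Let $X$ be a smooth quasi-projective $B$-scheme. Then, for all $\sC$, $e$ and $q$, the maps
\[
z^q(X,-)_{\sC,e}\to z^q(X,-),\qquad K^{(q)}(X,-)_{\sC,e}\to K^{(q)}(X,-)
\]
are weak equivalences.
\end{thm}

The equi-dimensional spectrum $E^{(q)}(X/B,-)$ of \cite[\S8]{Le06} is defined by the $W$ which meet $X_b\times F$ in codimension at least $q$ for all $b$ and $F$. Taking for $\sC$ the components of the closed fibers, and $e=0$, we obtain

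\begin{cor}
If moreover $B$ is semi-local, the maps
\[
z^q(X/B,-)\to z^q(X,-),\qquad K^{(q)}(X/B,-)\to K^{(q)}(X,-)
\]
are weak equivalences.
\end{cor}

By additivity, we may assume in the proofs that $X$ has pure relative dimension.

\subsection{Bounds}\label{sec:bounds}
Let $Y$ be smooth and quasi-projective, of relative dimension $d$. For a constructible function $m$ with values in $\Z$, let
\[
\Lambda(m)=\{w\mid\delta(w)>m(w)\}
\]
be the set of points which violate $m$.

\begin{defin}
Let $m=(m_n)$ be a sequence of constructible functions $m_n:Y\times\Delta^n\to\Z$. Let $\sS(m)$ consist, in degree $n$, of the closed sets disjoint from $\Lambda(m_n)$. We call $m$ a \emph{bound} if $\sS(m+j)$ is a support condition for every integer $j\ge0$. A bound is \emph{movable} if $m\ge\tr-q-\epsilon$ at every point.
\end{defin}

A bound $m$ gives a constructible function $m_P$ on $Y\times P$: take the minimum of the $m_k(w')$, over the non-degenerate simplices $\gamma:\Delta^k\to P$ and the points $w'$ with $\gamma(w')=w$. A closed set is disjoint from $\Lambda(m_P)$ exactly when its inverse image under every simplex is in $\sS(m)$. If $m$ is movable, then $m_P\ge\tr-q-\epsilon$.

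A constructible function $\mu:Y\to\Z$ defines a bound $[\mu]$ by
\[
[\mu]_n(w)=\mu(y)+\dim F,
\]
where $y$ is the image of $w$ in $Y$ and $F$ is the smallest face with $w\in Y\times F$. Indeed, $W$ is in $\sS([\mu])$ if and only if, for every simplex $\gamma:\Delta^k\to\Delta^n$ and every $y$, the points of $\gamma^{-1}(W)$ over $y$ have $\delta\le\mu(y)+k$. We abbreviate $E^{\sS([\mu])}$ to $E^\mu(Y)$. Thus $E^{(q)}(Y,-)=E^{d-q}(Y)$, and $E^{(q)}(Y,-)_{\sC,e}=E^\mu(Y)$ for
\begin{equation}\label{eq:mu}
\mu(y)=\min\Big(d-q,\ \min_{y\in C\in\sC}\big(\delta(C)+e(C)-q\big)\Big).
\end{equation}

For a closed subset $Z\subset Y$, define
\[
\mu_Z=d-q\ \text{ on }Z,\qquad\mu_Z=d-q-\epsilon\ \text{ on }Y\setminus Z.
\]
The bound $[\mu_Z]$ is movable. It asks for good position with respect to the faces and, away from $Z$, with respect to the fibers over $\Pi$.

\subsection{Working on one simplex}
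Let $m'\le m\le[d-q]$ be bounds, and let $E^{m/m'}$ be the cofiber of $E^{\sS(m')}\to E^{\sS(m)}$. A \emph{pair} consists of closed sets $W'\subset W\subset Y\times\Delta^n$ with $W\in\sS(m)$ and $W'\in\sS(m')$. It gives a map
\[
\iota_{W,W'}:\hocolim_FE^{W/W'}(Y\times F)\to E^{m/m'},
\]
where $F$ runs over the faces of $\Delta^n$ and the transition maps are restrictions.

\begin{lem}\label{lem:simplex}
(1) Every element of $\pi_*E^{m/m'}$ is in the image of some $\iota_{W,W'}$.

(2) Let $P=\Delta^1\times\Delta^n$, and let $\sW'\subset\sW\subset Y\times P$ be closed sets disjoint from $\Lambda(m'_P)$ and $\Lambda(m_P)$, respectively. For $i=0,1$ let $(\sW_i,\sW_i')$ be the restriction to $s=i$. Then the two maps
\[
\hocolim_FE^{\sW/\sW'}(Y\times\Delta^1\times F)\to E^{m/m'},
\]
given by restriction to $s=i$ followed by $\iota_{\sW_i,\sW'_i}$, are homotopic.
\end{lem}

\begin{proof}
(1) The homotopy colimit of a simplicial spectrum over the degrees at most $n$ may be computed over the poset of faces of $\Delta^n$ \cite[Lemma 1.2.4.17]{HA}. Every class comes from such a colimit. Each pair on a face extends to a pair on $\Delta^n$, by pull-back along a simplicial retraction. So this colimit is the filtered colimit of the sources of the $\iota_{W,W'}$.

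(2) Let $L(F)=E^{\sW/\sW'}(Y\times\Delta^1\times F)$, and let $\Delta[F]$ be the simplicial set of simplices of $F$. Pull-back along simplices gives maps of simplicial spectra
\[
(\Delta[1]\times\Delta[F])_+\wedge L(F)\to E^{m/m'},
\]
compatible in $F$, and hence a map from the homotopy coend over $F$. As $\Delta[1]\times\Delta[F]$ is contractible, this coend is $\hocolim L$. Restricting to $i\times\Delta[F]$, which is also contractible, identifies the map with each of the two maps in the statement.
\end{proof}

\section{Moving a germ}
\subsection{Clean maps}
Let $f:N\to T$ be a morphism of $B$-schemes, $\Sigma\subset N$ a finite set, and $\Lambda\subset T$ any set of points.

\begin{defin}
We say that $f$ is \emph{$\Lambda$-clean} on a closed subset $V\subset N$ if, after shrinking $N$ around $\Sigma$, we have $V\cap f^{-1}(\Lambda)\subset\Sigma$ and $V\to T$ is proper over an open set $O\supset\Lambda$.
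\end{defin}

The two conditions persist under further shrinking: remove from $O$ the image of the discarded part of $V$, which is closed in $O$ and disjoint from $\Lambda$. Hence cleanness passes to closed subsets and to finite unions.

Suppose that $V$ is open in a proper $T$-scheme $\bar V$. If all points of $\bar V$ over $\Lambda$ are in $\Sigma$, then $f$ is clean on $V$. Conversely, suppose that $f$ is clean on $V$ and that every irreducible component of $\bar V$ meets $\Sigma\cap V$. Then $V$ stays dense in $\bar V$ after shrinking, so it equals $\bar V$ over $O$. Thus all points of $\bar V$ over $\Lambda$ are in $\Sigma$.

\subsection{The perturbation}
Let $P$ be $\Delta^n$ or $\Delta^1\times\Delta^n$. In this subsection $Y$ is any quasi-projective $B$-scheme, $m:Y\times P\to\Z$ is a constructible function, and $\Lambda=\Lambda(m)$.

\begin{prop}\label{prop:clean}
Let $f:N\to Y\times P$ be a $B$-morphism with $N$ affine. Let $D\subset N$ be a closed subscheme with ideal $I$, $\Sigma\subset D$ a finite set, and $V\subset N$ a closed subset. For a face $G$ of $P$ put $V_G=V\cap f^{-1}(Y\times G)$. Suppose that, for some integers $d$ and $q$,
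\begin{enumerate}
\item[(a)] $Y$ is smooth of relative dimension $d$ at the images of the points of $\Sigma$;
\item[(b)] $m\ge\tr-q-\epsilon$;
\item[(c)] $\delta(v)\le d+\dim G-q-\epsilon(v)$ for every face $G$ and every $v\in V_G\setminus D$ which specializes to a point of $\Sigma$;
\item[(d)] $f$ is $\Lambda$-clean on $V\cap D$.
\end{enumerate}
Then there are an \'etale neighborhood $p:N'\to N$ of $D$ and a $B$-morphism $f':N'\to Y\times P$ such that
\begin{enumerate}
\item $f'$ and $fp$ agree modulo $I^2$;
\item $f'^*t\in(1+I\sO_{N'})\cdot(fp)^*t$ for each coordinate $t$ of $P$;
\item $f'$ is $\Lambda$-clean on $p^{-1}(V)$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat the faces $G$ one at a time, in order of increasing dimension. At each step we make a change satisfying (1) and (2), after which the map is clean on $V_G$ and on the faces already treated. Such a change preserves (a)--(d), and the last step, $G=P$, gives (3).

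Let $\tau$ be the product of the $f^*t$, where $t$ runs over the coordinates which do not vanish identically on $G$. Put $J=\tau I$, and let $D_G\subset N$ be the subscheme defined by $J$. It contains $D$, and it contains $V_{G'}$ for each face $G'$ already treated, since $G'\not\supset G$. The set $V_G\cap D_G$ is the union of $V_G\cap D$ and the $V_{G'}$ with $G'\subsetneq G$. So $f$ is clean on $V_G\cap D_G$.

Choose a linear isomorphism $P\cong G\times\A^c$ which is the identity on $G=G\times0$, and whose second component consists of the coordinates vanishing on $G$. Write $f=(\phi,\nu)$ with $\phi:N\to Y\times G$. We will change $\phi$ and keep $\nu$.

Put $r=d+\dim G$. Use the graph of $\phi$ to view $\Sigma$ in $N\times_BY\times G$, and let $A$ be its semi-local ring there. By (a), the ideal of the graph in $A$ has $r$ generators $u_1,\ldots,u_r$. Put $\fa=(u_1,\ldots,u_r)+JA$.

Any elements $h_i\in u_i+\fa^2$ define, near $\Sigma$, a subscheme $N'$ which is \'etale over $N$. By Nakayama's lemma,
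\[
(h_1,\ldots,h_r)+J^2A=(u_1,\ldots,u_r)+J^2A.
\]
Thus $p:N'\to N$ is an \'etale neighborhood of $D_G$, and the projection $\phi':N'\to Y\times G$ agrees with $\phi p$ modulo $J^2$. The map $f'=(\phi',\nu p)$ therefore satisfies (1). It satisfies (2), because each coordinate is either unchanged or pulls back to a factor of $\tau$. Nothing changes on $D_G$, so $f'$ is still clean on the faces already treated. It remains to choose the $h_i$.

Let $V_1$ be the union of those components of $V_G$ which meet $\Sigma$ and are not contained in $D_G$. Embed $N$ in some $\A^M_B$ and let $\bar V_1$ be the closure of $V_1$ in $\PP^M_B$. A proper specialization lowers $\delta$ by at least one, so (c) gives
\begin{equation}\label{eq:small}
\delta(v)\le r-q-\epsilon(v)\quad\text{for all }v\in\bar V_1.
\end{equation}
The scheme $Q=\bar V_1\times_BY\times G$ is quasi-projective and is proper over $Y\times G$. Its semi-local ring $A_1$ at $\Sigma\cap V_1$ is a quotient of $A$. Let $Q_0\subset Q$ be the closure of $\Spec A_1/\fa A_1$. This is the closure of the graph of $\phi$ on those components of $V_1\cap D_G$ which meet $\Sigma$. Since $f$ is clean on $V_1\cap D_G$, all points of $Q_0$ over $\Lambda$ are in $\Sigma$.

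Partition $Y\times G$ into finitely many locally closed sets $C$ on which $m$ has a constant value $m_C$. Put $Q_C=(\bar V_1\times_BC)\setminus Q_0$. If $x\in Q_C$ lies over $v\in\bar V_1$ and $w\in C$, then \eqref{eq:small} and (b) give
\[
\delta(x)\le\delta(v)+\tr(w)\le r+m_C.
\]
By Lemma~\ref{lem:avoid} we can choose successively sections $\sigma_1,\ldots,\sigma_r$ of invertible sheaves on $Q$ with two properties. First, $\sigma_i$ has an equation in $u_i+\fa^2A_1$. Second, for every $C$, it is non-zero at the generic points of $Q_C\cap\{\sigma_1=\cdots=\sigma_{i-1}=0\}$. Lift these equations to $h_i\in u_i+\fa^2$.

Let $\Gamma\subset Q$ be the common zero locus of the $\sigma_i$. Then $\delta(\Gamma\cap Q_C)\le m_C$, so no point of $\Gamma\setminus Q_0$ lies over $\Lambda$. Hence all points of $\Gamma$ over $\Lambda$ are in $\Sigma$. Near $\Sigma$, the set $p^{-1}(V_1)$ is open in $\Gamma$, and $f'$ is given on it by the proper map $\Gamma\to Y\times G$. So $f'$ is clean on $p^{-1}(V_1)$, and therefore on $p^{-1}(V_G)$.
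\end{proof}

\subsection{The homotopy}
Let $Y$ again be smooth and quasi-projective of relative dimension $d$, let $m'\le m\le[d-q]$ be bounds, and let $(W,W')$ be a pair in $Y\times\Delta^n$. Put $P=\Delta^1\times\Delta^n$, $\Lambda=\Lambda(m_P)$ and $\Lambda'=\Lambda(m'_P)$, so that $\Lambda\subset\Lambda'$. Note that $W\times\Delta^1$ is disjoint from $\Lambda$ and that $W'\times\Delta^1$ is disjoint from $\Lambda'$.

\begin{lem}\label{lem:homotopy}
Let $\Sigma$ be a finite set with $\Lambda'\cap(W\times0)\subset\Sigma\subset\Lambda'\setminus\Lambda$. Let $D_0\subset Y\times P$ be a closed subscheme containing $\Sigma$ and $\{s=0\}$, let $p:N\to Y\times P$ be an \'etale neighborhood of $D_0$, and put $V=p^{-1}(W\times\Delta^1)$. Let $f:N\to Y\times P$ be a $B$-morphism such that
\begin{enumerate}
\item $f=p$ on $D_0$;
\item $f^*t$ is a unit multiple of $p^*t$ for each coordinate $t$ of $P$;
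\item $f$ is $\Lambda'$-clean on $V$.
\end{enumerate}
Suppose that $f$ is \'etale, or that $E$ is $K$ or $z^q$. Then $\iota_{W,W'}$ factors up to homotopy through $\iota_{W_1,W_1'}$, for a pair with $W_1$ contained in the closure of $f(V\cap\{s=1\})$.
\end{lem}

\begin{proof}
Shrink $N$ so that $p(N)$ is disjoint from $W'\times\Delta^1$ and the conditions of cleanness hold, with an open set $O\supset\Lambda'$. Remove from $O$ the closed set $(W\times0)\setminus p(N)$, which is disjoint from $\Lambda'$, and replace $N$ by $f^{-1}(O)$. Put
\[
\sW=\overline{f(V)}\cup(W\times0),\qquad\sW'=\sW\setminus O.
\]
Then $\sW\cap O=f(V)$, so $\sW\cap\Lambda'\subset\Sigma$. Thus $\sW$ is disjoint from $\Lambda$, and $\sW'$ is disjoint from $\Lambda'$ and contains $W'\times0$.

If $E$ is $K$ or $z^q$, we have the maps $f_*$ of \eqref{eq:push}. If $f$ is \'etale, we construct such maps as follows. The fiber of the proper map $V\to O$ over a point $w\in\Lambda'$ is empty or is $\Spec k(w)$. So after shrinking $O$ around $\Lambda'$, the map $V\to O$ is a closed embedding. Then $V$ is open and closed in $f^{-1}(f(V))$, and we remove the rest of $f^{-1}(f(V))$ from $N$. Now $f^*:E^{f(V)}(O_G)\to E^V(N_G)$ is a weak equivalence by excision, and we let $f_*$ be its inverse.

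In both cases, for $G=\Delta^1\times F$, we obtain a map
\[
E^{W/W'}(Y\times F)\xrightarrow{p^*}E^V(N_G)\xrightarrow{f_*}E^{f(V)}(O_G)\simeq E^{\sW/\sW'}(Y\times G),
\]
natural in $F$. On $s=0$ the maps $f$ and $p$ are the same open immersion. Hence the restriction of this map to $s=0$ is the map which enlarges supports from $(W,W')$ to $(\sW_0,\sW'_0)$. By Lemma~\ref{lem:simplex}(2), $\iota_{W,W'}$ factors through $\iota_{\sW_1,\sW_1'}$.

By (2), $\sW_1\cap O=f(V\cap\{s=1\})$. Let $W_1$ be the closure of this set and let $W_1'=W_1\setminus O$. By the two axioms, $E^{W_1/W_1'}\to E^{\sW_1/\sW_1'}$ is a weak equivalence on every face, which completes the proof.
\end{proof}

\section{Chow's moving lemma}
\subsection{Horizontal moving}
The following form of the moving lemma is used in the proofs of both theorems. It holds for every $E$ satisfying the two axioms.

\begin{prop}\label{prop:horizontal}
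Let $Y$ be smooth and quasi-projective of relative dimension $d$, and let $Z\subset Y$ be closed. Let $m^0\le[\mu_Z]$ be a movable bound which agrees with $[\mu_Z]$ over $Z$. Then $E^{\sS(m^0)}\to E^{\mu_Z}(Y)$ is a weak equivalence.
\end{prop}

\begin{proof}
The bounds $\min(m^0+j,[\mu_Z])$, $j\ge0$, are movable, and in each degree they equal $[\mu_Z]$ for large $j$. So it suffices to show that $E^{m/m'}$ is weakly contractible for two consecutive ones, $m'\le m\le m'+1$. By Lemma~\ref{lem:simplex}(1), we must show that $\iota_{W,W'}$ is null for each pair.

With $P$, $\Lambda$ and $\Lambda'$ as in Lemma~\ref{lem:homotopy}, put $\Sigma=\Lambda'\cap(W\times0)$. On a locally closed set $C$ where $m'_P$ has the constant value $c$, we have $\delta((W\times0)\cap C)\le c+1$. The points of $\Sigma\cap C$ are therefore generic points of $(W\times0)\cap C$, and $\Sigma$ is finite. No point of $\Sigma$ lies over $Z$, since $m=m'$ there.

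Let $N\subset Y\times P$ be an affine open neighborhood of $\Sigma$ on which $s\ne1$. Apply Proposition~\ref{prop:clean} to the inclusion of $N$, with the function $m'_P$, $D=\{s=0\}$ and $V=N\cap(W\times\Delta^1)$. Conditions (a), (b) and (d) are clear. Condition (c) holds because $W\in\sS([\mu_Z])$ and no generization of a point of $\Sigma$ lies over $Z$.

The resulting map $f'$ agrees with an \'etale map to first order along $D$, so it is \'etale near $\Sigma$. Thus Lemma~\ref{lem:homotopy} applies. Since $s\neq1$ on $N$, it gives $W_1=\emptyset$, and $\iota_{W,W'}$ is null.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:A}}
Take $\Pi=\emptyset$. Condition (2) says that $\dim C_b\le\delta(C)+e(C)$ for all $C$ and $b$. So it implies that the function $\mu$ of \eqref{eq:mu} satisfies $\mu\ge\tr-q$, and $[\mu]$ is movable. Proposition~\ref{prop:horizontal}, with $Z=\emptyset$, gives (1).

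Conversely, suppose that some $x\in C_b$ has $\tr(x)>\delta(C)+e(C)$. Put $q=\dim\sO_{B,b}$. The codimension of $x$ in $C$ is
\[
\delta(C)-\tr(x)+q<q-e(C).
\]
Let $E^W(Y)$ be the Eilenberg--Mac~Lane spectrum of the group of locally constant functions $Y_b\to\Z$ which vanish outside $W$. This group is free on the generic points of $Y_b$ lying in $W$, so $E$ satisfies both axioms. The closure of $X_b$ has codimension $q$ in $X$, so $E^{(q)}(X,-)$ is the constant simplicial group of all locally constant functions on $X_b$. On the other hand, no support allowed in degree zero of $E^{(q)}(X,-)_{\sC,e}$ contains $x$. Hence \eqref{eq:main} is not surjective on $\pi_0$. \qed

\section{Equi-dimensional supports}
In this section $B$ has dimension one, the points of $\Pi$ have perfect residue fields, and $E$ is $K$ or $z^q$.

\subsection{Semi-local simplices}
For a semi-local ring $R$, let $S_n(R)$ be the localization of $R[t_0,\ldots,t_n]/(\sum t_i-1)$ at the polynomials whose values at the vertices are units of $R$. These rings are semi-local, and they form a simplicial ring $S_\bullet(R)$.

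\begin{lem}\label{lem:semilocal}
Let $R$ be a semi-local principal ideal domain. Then $\GL_r(S_\bullet(R))$ is contractible for every $r$, and the rank map $K(S_\bullet(R))\to\Z$ is a weak equivalence.
\end{lem}

\begin{proof}
The element $t_0\in S_1(R)$ connects $0$ and $1$, so the simplicial ring $S_\bullet(R)$ is a contractible Kan complex. Thus a compatible family of matrices on the boundary of $\Delta^n$ extends to a matrix over $S_n(R)$. Such a matrix is invertible as soon as its values at the vertices are. This proves the first assertion.

It follows that the realization of $B\GL(S_\bullet(R))^+$ is acyclic. Being a connected infinite loop space, it is contractible. Each $S_n(R)$ is a regular semi-local domain, so it has $K_0=\Z$ and no negative $K$-groups. This gives the second assertion.
\end{proof}

\subsection{Vertical points}
\begin{prop}\label{prop:vertical}
Let $Y$ be smooth and quasi-projective of relative dimension $d$, and let $Z\subset Y$ be closed of codimension at least $q$. Then $E^{\mu_\emptyset}(Y)\to E^{\mu_Z}(Y)$ is a weak equivalence.
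\end{prop}

The proof occupies this subsection. Adding one component of $Z$ at a time, we may compare $m'=[\mu_{Z'}]$ with $m=[\mu_Z]$, where $Z=Z'\cup\bar z$ and $z\notin Z'$. A point of $\Lambda(m'_n)\setminus\Lambda(m_n)$ lies over $\Pi$ and in some $\bar z\times F$, and has $\delta=d-q+\dim F$. So the two support conditions are equal, unless $z$ lies over some $b\in\Pi$ and $\delta(z)=d-q$. We assume this from now on. The points in question are then the generic points of the $z\times F$; we denote this finite set by $\Sigma_1$.

The ring $\sO_{Y_b,z}$ is regular of dimension $q-1$. Lift a regular system of parameters to $\sO_{Y,z}$, and let $R$ be the quotient of $\sO_{Y,z}$ by the lifts. This is a discrete valuation ring, flat over $B$, whose closed fiber is $\Spec k(z)$. Let $H\subset Y$ be the closure of $\Spec R$. It is integral, and its fibers over $B$ have dimension at most $d-q+1$. Since $k(b)$ is perfect, $H$ is smooth over $B$ at $z$, of relative dimension $d-q+1$. This is our only use of perfectness.

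Let $\sT'\subset\sT$ consist of the members of $\sS(m')$ and of $\sS(m)$ which lie over $H$.

\begin{lem}\label{lem:lift}
The map $E^{\sT'}\to E^{\sT}$ is a weak equivalence.
\end{lem}

\begin{proof}
Let $\Theta$ consist of the generic point of $H$ and of those generic points of the fibers of $H$ over $\Pi$ which are not in $Z$. We have $\delta=\mu_Z+1$ on $\Theta$, and $\delta\le\mu_Z$ on $H\setminus\Theta$. So a closed subset of $H\times\Delta^n$ is in $\sT$ if and only if it misses the vertices over $\Theta$. It is in $\sT'$ if and only if it also misses the vertices over $z$.

By localization, excision and d\'evissage, the cofiber in degree $n$ is therefore
\begin{equation}\label{eq:cofiber}
\hocolim_{W\in\sT(n)}\bar E^W(\Spec S_n(R)),
\end{equation}
where $\bar E=K$ if $E=K$, and $\bar E=z^1$ if $E=z^q$. This identification respects the simplicial structure, because the embedding of $H$ in $Y$ is Tor-independent of the structure maps of $\Delta^*$.

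Let $A$ be the normalization of the semi-local ring of $H$ at $\Theta\cup\{z\}$. By the Krull--Akizuki theorem it is a semi-local principal ideal domain. Let $A'$ be obtained from $A$ by inverting a generator of the unique prime over $z$. Integral morphisms are closed. So we may let $W$ in \eqref{eq:cofiber} run instead over the hypersurfaces $\{g=0\}\subset\Delta^n_A$ for which the values of $g$ at the vertices are units of $A'$.

In $\Spec S_n(A)$, all closed points of such a hypersurface lie over $z$, so the hypersurface is contained in $\Spec S_n(R)$. By excision we may thus replace $S_n(R)$ by $S_n(A)$ in \eqref{eq:cofiber}. Inverting all the $g$ in $S_n(A)$ gives $S_n(A')$. Hence for $K$-theory, \eqref{eq:cofiber} is the fiber of $K(S_n(A))\to K(S_n(A'))$. For cycles it is $S_n(A')^\times/S_n(A)^\times$, since $S_n(A)$ is factorial. In both cases the total spectrum is weakly contractible by Lemma~\ref{lem:semilocal}.
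\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vertical}]
Let $(W,W')$ be a pair in $Y\times\Delta^n$. By Lemmas~\ref{lem:simplex}(1) and \ref{lem:lift}, it suffices to factor $\iota_{W,W'}$ through $\iota_{W_1,W_1'}$ with $W_1\subset H\times\Delta^n$. A proper generization of $z$ has $\delta>d-q$, so it is not in $Z$. Consequently
\begin{equation}\label{eq:near}
\delta(w)\le d+\dim F-q-\epsilon(w)
\end{equation}
for each $w\in W\cap(Y\times F)$ which lies over a proper generization of $z$.

\emph{Step 1: the end of the homotopy.} Let $D_1=\bar z\times\Delta^n\subset Y\times\Delta^n$, with ideal $I$. By Lemma~\ref{lem:extend}, applied at $\Sigma_1$, the projection $D_1\to\bar z\subset H$ extends to an \'etale neighborhood of $D_1$. Together with the projection to $\Delta^n$, this gives a map to $H\times\Delta^n$.

Apply Proposition~\ref{prop:clean} to this map, with $(H,d-q+1,1)$ in place of $(Y,d,q)$, with the restriction of $m'_n$ as the function, and with the inverse image of $W$ as $V$. Condition (a) holds by the choice of $H$. Condition (b) holds because $\tr\le d-q+1+\dim F$ on $H\times F$. Condition (c) is \eqref{eq:near}. Condition (d) holds because $W\cap D_1$ is closed and meets $\Lambda(m'_n)$ only in $\Sigma_1$.

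We obtain an \'etale neighborhood $N_1$ of $D_1$ and a map
\[
f_1:N_1\to H\times\Delta^n\subset Y\times\Delta^n.
\]
It is the inclusion on $D_1$, it is $\Lambda(m'_n)$-clean on the inverse image of $W$, and $f_1^*t_i=g_it_i$ with $g_i\equiv1$ modulo $I$.

\emph{Step 2: a neighborhood of the prism.} Let $P$, $\Lambda$ and $\Lambda'$ be as in Lemma~\ref{lem:homotopy}. Let $\Sigma$ be the set of generic points of the $z\times\gamma(\Delta^k)$, for $\gamma$ a non-degenerate simplex of $P$. Then $\Sigma=\Lambda'\setminus\Lambda$. On $s=1$, the sets $\Sigma$ and $\Lambda'$ restrict to $\Sigma_1$ and $\Lambda(m_n')$. Let $D_0\subset Y\times P$ be defined by the ideal $sI$; it is the union of $\{s=0\}$ and $\bar z\times P$.

After shrinking, we may embed $N_1$ as a closed subscheme of $\A^r\times U$, where $U$ is an affine open neighborhood of $\Sigma_1$ in $Y\times\Delta^n$, in such a way that the coordinates $u_1,\ldots,u_r$ of $\A^r$ vanish over $D_1$. Since $N_1$ is \'etale over $U$, it is defined near $\Sigma_1$ by equations $h_1,\ldots,h_r$ with $dh_i=du_i$ in $\Omega_{\A^r\times U/U}|_{N_1}$. Then $h_i-u_i\in I+(u_1,\ldots,u_r)^2$. Place $\Sigma$ in the zero section of $\A^r\times U\times\Delta^1$. Near $\Sigma$, the equations
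\[
(1-s)u_i+sh_i=0,\qquad i=1,\ldots,r,
\]
define an \'etale neighborhood $p:N\to Y\times P$ of $D_0$. Its fiber at $s=1$ is a Zariski open neighborhood of $\Sigma_1$ in $N_1$.

\emph{Step 3: the homotopy.} Let $D\subset N$ be the scheme-theoretic union of $D_0$ and $\{s=1\}$, which intersect in $D_1$. The maps $p$ on $D_0$ and $f_1$ on $\{s=1\}$ glue to a map $D\to Y\times P$. By Lemma~\ref{lem:extend}, its component to $Y$ extends over $N$, after we replace $N$ by an \'etale neighborhood of $D$. To extend the component to $P$, choose functions $\tilde g_i$ on $N$ equal to $1$ on $D_0$ and to $g_i$ on $\{s=1\}$, and use the coordinates
\[
s,\qquad\tilde g_it_i\Big/\sum_j\tilde g_jt_j.
\]

Apply Proposition~\ref{prop:clean} to the resulting map, with the function $m'_P$, the subscheme $D$, and $V=p^{-1}(W\times\Delta^1)$. Conditions (a) and (b) are clear, and (c) follows from \eqref{eq:near}. As for (d), the map is clean on $V\cap D_0$ because $(W\times\Delta^1)\cap\Lambda'\subset\Sigma$, and it is clean on $V\cap\{s=1\}$ by Step 1.

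The new map satisfies the hypotheses of Lemma~\ref{lem:homotopy}, and it equals $f_1$ on $s=1$. That lemma gives a factorization with $W_1\subset H\times\Delta^n$, as required.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:B}}
Let $d$ be the relative dimension of $X$. Let $\Pi$ be any finite set of closed points which contains the images of the non-dominant members of $\sC$. Let $\mu$ be the function \eqref{eq:mu} on $X$, and put $\mu'=\min(\mu,d-q-\epsilon)$. We have $\tr\le\delta(C)+\epsilon$ on each $C\in\sC$, so $\mu'\ge\tr-q-\epsilon$.

\begin{lem}\label{lem:retract}
The map $E^{\mu'}(X)\to E^\mu(X)$ is a weak equivalence.
\end{lem}

\begin{proof}
Fix $a\ge0$, put $Y=X\times\Delta^a$, and let $Z\subset Y$ be a member of $\sS([\mu])$. Let $\sD^Z(a,n)$ be the family of closed sets $V\subset X\times\Delta^a\times\Delta^n$ with the following property. For every simplex $\gamma:\Delta^k\to\Delta^a\times\Delta^n$, each point $w\in\gamma^{-1}(V)$ which does not lie over $Z$ satisfies
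\[
\delta(w)\le\mu'(x)+k,
\]
where $x$ is the image of $w$ in $X$.

For fixed $a$ this is a support condition on $Y$, defined by a bound $m^0$. Over $Z$ we take $m^0=[\mu_Z]$, which imposes no condition because $\codim_YZ\ge q$. Elsewhere we take $m^0=\mu'(x)+k$, where $k$ is the least dimension of a non-degenerate simplex whose image contains the point. This bound is movable because $\mu'\ge\tr-q-\epsilon$. We have $m^0\le[\mu_Z]$ because each face $\Delta^a\times F$ is the image of a non-degenerate simplex. Consider the square
\[
\begin{array}{ccc}
E^{\sD^\emptyset(a,-)}&\longrightarrow&E^{\sD^Z(a,-)}\\
\downarrow&&\downarrow\\
E^{\mu_\emptyset}(Y)&\longrightarrow&E^{\mu_Z}(Y).
\end{array}
\]
The vertical maps are weak equivalences by Proposition~\ref{prop:horizontal}, and the lower map is one by Proposition~\ref{prop:vertical}. Hence so is the upper map.

Let $\sD(a,n)$ be the filtered union of the $\sD^Z(a,n)$ over all $Z$. The families $\sD^\emptyset$ and $\sD$ are stable under the structure maps in both variables, so they define bisimplicial spectra. We have shown that $E^{\sD^\emptyset}\to E^\sD$ is a weak equivalence for each fixed $a$. It is therefore a weak equivalence on diagonals.

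If $W\subset X\times\Delta^a$ is in $\sS([\mu])$, then $W\times\Delta^a$ is in $\sD^W(a,a)$. Conversely, the restriction of a member of $\sD^Z(a,a)$ to the diagonal of $\Delta^a\times\Delta^a$ is in $\sS([\mu])$: its points outside $Z$ satisfy the bound $[\mu']$, and the points of $Z$ satisfy $[\mu]$. So pull-back by the first projection and by the diagonal make $E^\mu(X)$ a retract of the diagonal of $E^\sD$. The same maps make $E^{\mu'}(X)$ a retract of the diagonal of $E^{\sD^\emptyset}$. Thus the map in the lemma is a retract of a weak equivalence.
\end{proof}

To finish, consider the square
\[
\begin{array}{ccc}
E^{\mu'}(X)&\longrightarrow&E^{(q)}(X,-)_{\sC,e}\\
\downarrow&&\downarrow\\
E^{d-q-\epsilon}(X)&\longrightarrow&E^{(q)}(X,-).
\end{array}
\]
The horizontal maps are weak equivalences by Lemma~\ref{lem:retract}, applied to $\sC$ and to the empty family with the same $\Pi$. The left map is a weak equivalence by Proposition~\ref{prop:horizontal}. Hence the right map is one too. \qed

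\section{Functoriality and an example}
\subsection{Pull-back}
Let $f:Y\to X$ be a $B$-morphism, with $X$ smooth and quasi-projective and $Y$ irreducible. Let $E^{(q)}(X,-)_f$ be defined by those supports for $E^{(q)}(X,-)$ whose inverse image meets each $Y\times F$ in codimension at least $q$.

\begin{cor}
The map $E^{(q)}(X,-)_f\to E^{(q)}(X,-)$ is a weak equivalence in each of the following cases:
\begin{enumerate}
\item $Y$ is smooth over $B$;
\item $B$ is as in Theorem~\ref{thm:B}, and $E$ is $K$ or $z^q$.
\end{enumerate}
\end{cor}

\begin{proof}
We argue as in \cite[\S7.4]{Le06}. Partition $f(Y)$ into a finite set $\sC$ of irreducible locally closed sets $C$, over each of which the fibers of $f$ have a constant dimension $k(C)$. Put $e(C)=\delta(Y)-\delta(C)-k(C)$, which is non-negative. The maximum of $\delta$ on the fiber over a point $w\in C\times F$ is $\delta(w)+k(C)$. Hence $E^{(q)}(X,-)_f=E^{(q)}(X,-)_{\sC,e}$, and (2) follows from Theorem~\ref{thm:B}. In case (1) we have $\dim C_b+k(C)\le\dim Y_b\le\delta(Y)$, so Theorem~\ref{thm:A} applies.
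\end{proof}

In case (1) this defines $f^*:E^{(q)}(X,-)\to E^{(q)}(Y,-)$ in the stable homotopy category, with no sheafification. Case (2) includes the inclusion of a component of a closed fiber.

\subsection{Quasi-projectivity}
The hypothesis on $X$ cannot be dropped from either theorem.

\begin{exm}
Let $X$ be a smooth complete toric variety over a field which is not projective. Let $\sC$ be the set of torus-fixed points, and take $e=0$ and $E=z^1$. A prime divisor which misses $\sC$ contains no invariant curve, so it has non-negative degree on each of them. If such divisors generated $\operatorname{Pic}X$, then each invariant curve would meet one of them, and the sum of these divisors would be ample. So \eqref{eq:main} is not surjective on $\pi_0$. The same argument applies over $\Spec\Z$ to the toric scheme with the same fan and its fixed sections, by restriction to the generic fiber.
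\end{exm}

\end{document}
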